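\documentclass[11pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmw}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Bc}{\overline{B}}

\title{Smoothing four-manifolds with an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C23, 57K40, 57R10}

\begin{document}

\begin{abstract}
We show that a topological $4$-manifold is smoothable if it carries a metric of curvature bounded above in the sense of Alexandrov, for instance a locally $\CAT(0)$ metric. A compact homology $4$-manifold carries a metric of curvature bounded above if and only if it can be triangulated.
\end{abstract}
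\maketitle

\section{Introduction}

A metric space has \emph{curvature bounded above} if, for some $\kappa\in\R$, each of its points has a $\CAT(\kappa)$ neighbourhood. Closed Riemannian manifolds have this property, and by a theorem of Berestovskii every compact polyhedron admits such a metric \cite{Ber}. Manifolds of dimension at most three are always smoothable, whereas in each dimension $n\geq5$ there are closed locally $\CAT(0)$ manifolds that are not (cf. \cite{DJ,DJL} or Section \ref{sub:higher}). We settle the remaining dimension.

\begin{thmw}
Let $X$ be a metric space of curvature bounded above.
\begin{enumerate}
\item[(i)] If $X$ is a topological $4$-manifold without boundary, then $X$ admits a smooth structure.
\item[(ii)] If $X$ is a compact homology $4$-manifold, then $X$ is homeomorphic to a finite simplicial complex.
\end{enumerate}
\end{thmw}

Hence a closed $4$-manifold admits a metric of curvature bounded above if and only if it is smoothable. This is more restrictive than the vanishing of the Kirby--Siebenmann invariant. It excludes not only Freedman's $E_8$-manifold but also, by Donaldson's theorem, the connected sum of two copies of it \cite{FQ,Don}. It also follows that there is a closed aspherical $4$-manifold with $\CAT(0)$ fundamental group which is not homotopy equivalent to any closed locally $\CAT(0)$ manifold (cf. Section \ref{sub:higher}).

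For polyhedral metrics part (i) is a well-known consequence of the Poincar\'e conjecture. A general metric comes with no triangulation, and its singular points may be dense. In this generality Lytchak and Nagano proved that a homology manifold of curvature bounded above is a manifold outside a discrete set \cite{LN}. Building on work of P.~Thurston \cite{Thu}, Lytchak, Nagano and Stadler proved that a $\CAT(0)$ $4$-manifold is homeomorphic to $\R^4$ and that its distance spheres are $3$-spheres \cite{LNS}. These are the closest earlier results, and we use both. They describe balls and universal covers, and so they do not decide whether a closed manifold is smoothable. To our knowledge this question was open even for $\kappa=0$. Note that a locally $\CAT(0)$ metric on a smooth $4$-manifold cannot always be replaced by a Riemannian metric of nonpositive curvature \cite{DJL}.

Our proof shares its coning step with Lange's smoothing of piecewise linear manifolds \cite{Lange}, which for the trivial group recovers a classical theorem of Cairns. There the smooth structure is first built on product neighbourhoods, until only isolated points remain. Each of these is then enclosed by a suitably adjusted link. Three-dimensional topology identifies the link with the round sphere, the identification is extended radially, and the resulting ball is glued in. We work with the distance function to a finite net, in the spirit of the Morse theories in \cite{GS,GR}. Two new steps make this work. First, every hypersurface that meets each radius of a small ball exactly once is a $3$-sphere (Proposition \ref{prp:star}). This yields product neighbourhoods away from finitely many critical points. Second, a critical point, however degenerate, can be passed by attaching a single star-shaped set, and this set is a cone over $S^3$ (Section \ref{sub:critical}). In contrast to \cite{Lange} we do not treat group actions, and we make no claim about uniqueness of the smooth structure.

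\section{Preliminaries}

\subsection{Spaces with an upper curvature bound}\label{sub:cba}

We refer to \cite{BH} for the basic theory. We write $d_p$ for the distance to a point $p$, and $B_R(p)$, $\Bc_R(p)$ and $S_R(p)$ for the open ball, the closed ball and the sphere of radius $R$ about $p$.

Until Section \ref{sub:conclusion} we assume that $X$ is a compact space of curvature bounded above and that $E\subset X$ is a finite set such that $X\setminus E$ is a $4$-manifold without boundary. After rescaling, every closed ball of radius $10$ is $\CAT(\kappa)$ for some $\kappa>0$ with $20<\pi/(2\sqrt\kappa)$. In such a ball the geodesic $[x,y]$ is unique and depends continuously on $x$ and $y$. Moreover, for every point $p$ of the ball the function $d_p$ is convex and $d_p^2$ is strictly convex on the ball.

We call $\Bc_R(q)$ \emph{admissible} if $0<R\leq1$ and $\Bc_{2R}(q)\cap E=\emptyset$. A \emph{radius} of an admissible ball is a unit speed geodesic $\gamma_v:[0,R]\to X$ from $q$ to a point $v\in S_R(q)$. Geodesics in a manifold of curvature bounded above can be extended \cite[II.5.12]{BH}, so every point of the ball lies on a radius.

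\begin{thm}[Lytchak--Nagano--Stadler]\label{thm:spheres}
If $\Bc_R(q)$ is admissible, then $S_R(q)$ is homeomorphic to $S^3$.
\end{thm}

In \cite{LNS} this is proved for all distance spheres in a complete $\CAT(0)$ topological $4$-manifold. The version above reduces to that case by \cite{LS}, where the ball $B_{2R}(q)$ is made into a complete $\CAT(-1)$ space by a conformal change whose factor is a function of $d_q$. Such a change preserves the topology and the family of distance spheres about $q$.

\subsection{Approximating maps by homeomorphisms}

A compact subset of an $n$-manifold is \emph{cellular} if it is the intersection of a sequence of closed $n$-cells, each containing the next in its interior. It is \emph{cell-like} if it is null-homotopic in each of its neighbourhoods. A proper surjection is called cellular or cell-like if all its fibres are. The next theorem is due to Armentrout and Siebenmann for $n=3$ \cite{Arm,Sie1} and to Quinn for $n=4$ \cite{Qui}.

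\begin{thm}\label{thm:CE}
Let $\pi:M\to N$ be a map between metric $n$-manifolds without boundary. Suppose that $n=3$ and $\pi$ is cellular, or that $n=4$ and $\pi$ is cell-like. Then for every continuous function $\delta:N\to(0,\infty)$ there is a homeomorphism $\psi:M\to N$ with $d(\psi(z),\pi(z))<\delta(\pi(z))$ for all $z\in M$.
\end{thm}

A map between compact metric spaces is a \emph{near-homeomorphism} if it is a uniform limit of homeomorphisms. We note that
\begin{equation}\label{eq:factor}
\text{if $\alpha$ and $\beta\circ\alpha$ are near-homeomorphisms, then so is $\beta$.}
\end{equation}
Indeed, if homeomorphisms $\alpha_i$ and $\psi_i$ converge to $\alpha$ and $\beta\circ\alpha$, then $\psi_i\circ\alpha_i^{-1}$ converges to $\beta$.

\begin{thm}[Brown \cite{Bro}]\label{thm:brown}
The inverse limit of a sequence $Q^1\leftarrow Q^2\leftarrow\cdots$ of compact metric spaces and near-homeomorphisms is homeomorphic to $Q^1$.
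\end{thm}

\subsection{Recognising fibre bundles}

The homeomorphism group of a closed manifold is locally contractible \cite{EK}. A theorem of Dyer and Hamstrom \cite{DH} therefore has the following special case.

\begin{thm}\label{thm:DH}
Let $u:Y\to[a,b]$ be a continuous map from a compact metric space all of whose fibres are homeomorphic to $S^3$. Suppose that for every $\eta>0$ there is some $\delta>0$ such that for $|t-t'|<\delta$ some homeomorphism $u^{-1}(t')\to u^{-1}(t)$ moves all points by less than $\eta$. Then $u$ is a trivial fibre bundle.
\end{thm}

A real function $u$ on a $4$-manifold is a \emph{topological submersion} at a point if it is the last coordinate of a topological chart about this point. A proper topological submersion to an open interval is a trivial fibre bundle \cite[\S6]{Sie2}.

\subsection{Recognising $3$-manifolds with boundary}

The following lemma combines standard results. Mitchell's theorem is used in a similar way in \cite{LNS}.

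\begin{lem}\label{lem:boundary}
Let $F$ be a closed $3$-manifold, let $\rho:F\to\R$ be continuous, and put $P=\{\rho\leq r\}$ and $\Sigma=\{\rho=r\}$. Suppose that every $y\in\Sigma$ has a neighbourhood $U$ in $F$ with a homotopy $H_s:U\to F$, $0\leq s\leq s_0$, where $s_0>0$, such that
\[
H_0(z)=z\quad\text{and}\quad\rho(H_s(z))\leq\rho(z)-s .
\]
Then $P$ is a compact $3$-manifold with boundary $\Sigma$.
\end{lem}

\begin{proof}
Near $y\in\Sigma$ the map $z\mapsto H_{\max(\rho(z)-r,0)}(z)$ is a retraction to $P$. Hence $P$ is a Euclidean neighbourhood retract. Let $\beta:U\to[0,s_0]$ be continuous with compact support and $\beta(y)>0$. The maps $z\mapsto H_{\tau\beta(z)}(z)$, $\tau\in[0,1]$, extended by the identity, deform the pair $(P,P\setminus\{y\})$ into $P\setminus\{y\}$. So the local homology of $P$ vanishes at the points of $\Sigma$, and $P$ is a homology $3$-manifold with boundary $\Sigma$. By Mitchell's theorem \cite{Mit} the set $\Sigma$ is empty or a homology $2$-manifold without boundary. Thus it is a closed surface \cite[V.16.32]{Bre}.

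Near $y$ this surface has two sides in $F$. At least one of them lies in $P$, because $H_s(y)\in P\setminus\Sigma$ for $s>0$. They do not both lie in $P$, because the local homology of $P$ at $y$ vanishes. A small loop in $P\setminus\Sigma$ near $y$ bounds a small singular disc in $P$. Applying $H_s$ for small $s$, we see that it also bounds one in $P\setminus\Sigma$. By Bing's theorem a surface in a $3$-manifold is tame from a side that is locally simply connected in this sense \cite{Bing,BC}. That is, $P$ is a manifold with boundary $\Sigma$.
\end{proof}

\subsection{Gluing smoothable $4$-manifolds}

Every compact manifold of dimension at most three has a smooth structure, which is unique up to isotopy \cite{Moi,Mun}. As in \cite{Lange}, this uniqueness allows us to glue in dimension four. We have to allow the gluing region to be wildly embedded.

\begin{lem}\label{lem:gluing}
Let $D$ and $V$ be compact smoothable $4$-manifolds, and let $P$ be a compact $3$-manifold with interior $P^\circ$ that is topologically embedded in both $\partial D$ and $\partial V$. Suppose that $N=D\cup_PV$ is a $4$-manifold with boundary $(\partial D\cup\partial V)\setminus P^\circ$. Then $N$ is smoothable.
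\end{lem}

\begin{proof}
Choose a collar $\partial P\times[0,2]$ in $P$. Define $\varphi:P\to[0,1]$ by $\varphi(y,s)=\min(s,1)$ on the collar and by $\varphi=1$ elsewhere, and put $P_0=\{\varphi=1\}$. The surface $\partial P_0$ is bicollared in $P^\circ$, and $P^\circ$ is open in both $\partial D$ and $\partial V$. Hence a smooth structure on $P_0$ extends to $\partial D$ and to $\partial V$. By uniqueness up to isotopy and the existence of collars, these extensions are induced by smooth structures on $D$ and $V$. Gluing and rounding corners shows that $D\cup_{P_0}V$ is smoothable.

Let $M=D\cup(P\times[-1,1])\cup V$, where the two ends of the cylinder are attached to $P\subset\partial D$ and to $P\subset\partial V$. We claim that $M$ is homeomorphic to $D\cup_{P_0}V$. There is a homeomorphism
\[
P\times[0,1]\to T=\{(p,t)\in P\times\R\mid 0\leq t\leq\varphi(p)\}
\]
that fixes $P\times\{0\}$ pointwise and maps $P\times\{1\}$ onto $P_0\times\{1\}$. Over the collar it is the product of the identity of $\partial P$ with a homeomorphism from a rectangle to a trapezium, and elsewhere it is the identity. Since $\varphi$ extends continuously by zero to $\partial D$, pushing along the lines of a collar of $\partial D$ gives a homeomorphism $D\cup_PT\to D$ that sends $(p,\varphi(p))$ to $p$. The same holds for $V$. Applying this to both halves of the cylinder proves the claim. It also shows that
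\[
\partial M=(\partial D\setminus P^\circ)\cup(\partial P\times[-1,1])\cup(\partial V\setminus P^\circ).
\]

Collapsing the arcs $\{p\}\times[-1,1]$ defines a cell-like map $k:M\to N$ with $k^{-1}(\partial N)=\partial M$. Its restriction $k_0:\partial M\to\partial N$ is a cell-like map between closed $3$-manifolds. By the Poincar\'e conjecture such a map is cellular (cf. \cite{Sie1}), so it is a near-homeomorphism. By local contractibility of the homeomorphism group of $\partial N$, we can join the terms of an approximating sequence by small isotopies. This gives a homotopy $k_t:\partial M\to\partial N$, $t\in[0,1]$, which consists of homeomorphisms for $t>0$.

Attach external collars to $M$ and $N$ and extend $k$ over them by $(z,t)\mapsto(k_t(z),t)$. The extension is cell-like and restricts to a homeomorphism between the new boundaries. Apply Theorem \ref{thm:CE} to the interiors, with $\delta$ the distance to the boundary. The resulting homeomorphism extends by $k_1$ to the boundaries. Hence $N$ is homeomorphic to $M$.
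\end{proof}

\section{Proof of the main result}

We first study star-shaped subsets of admissible balls. They will provide both the product neighbourhoods and the cones from which $X$ is assembled.

\subsection{Radial projections}

Let $\Bc_R(q)$ be admissible. For $0<s\leq R$ let
\[
\pi_s:S_R(q)\to S_s(q),\qquad \pi_s(v)=\gamma_v(s),
\]
be the radial projection. It is surjective, but it need not be injective, since geodesics can branch. For $s<s'$ every fibre of $\pi_{s'}$ lies in a fibre of $\pi_s$. The next lemma goes back to P.~Thurston \cite{Thu}. We include a proof in our local setting.

\begin{lem}\label{lem:cellular}
The maps $\pi_s$ are cellular.
\end{lem}

\begin{proof}
Let $s<R$, $y\in S_s(q)$, $Z=\pi_s^{-1}(y)$ and $B=B_R(q)$. The compact set $T=\{z\in\Bc_R(q)\mid y\in[q,z]\}$ contracts along geodesics to $y$, and $T\setminus B=Z$. Both $B$ and $B\setminus T$ contract along geodesics to $q$. Duality in the $4$-manifold $B$, with coefficients in $\Z_2$, gives
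\[
\check H^i(T,Z)\cong\check H^i_c(T\cap B)\cong H_{4-i}(B,B\setminus T)=0
\]
for all $i$. So $Z$ has the \v Cech cohomology of a point.

By a theorem of Wright \cite{Wri}, a surjection between closed $3$-manifolds with $\Z_2$-acyclic fibres is cellular over the complement of a finite set $A$. Apply Theorem \ref{thm:CE} over this complement, with $\delta$ tending to zero at $A$. We obtain a map $S_R(q)\to S_s(q)$ that has the same fibres over $A$ as $\pi_s$ and is a homeomorphism elsewhere. Under this map the preimage of a small coordinate ball about a point of $A$ is bounded by a bicollared $2$-sphere in $S_R(q)\cong S^3$. By the Schoenflies theorem it is a $3$-cell. So the fibres over $A$ are cellular as well.
\end{proof}

\subsection{Star-shaped hypersurfaces}

If geodesics did not branch, the next statement would follow at once from Theorem \ref{thm:spheres}. In general we approximate a level set by staircases made of pieces of distance spheres. Brown's theorem has been applied to inverse limits of distance spheres in \cite{DJ}.

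\begin{prp}\label{prp:star}
Let $u$ be a continuous function on an admissible ball $\Bc_R(q)$. Suppose that on every radius the function $u$ takes every value $t\in[a,b]$ exactly once, and does so at an interior point of the radius. Then $u:u^{-1}([a,b])\to[a,b]$ is a trivial fibre bundle with fibre $S^3$.
\end{prp}

\begin{proof}
Put $S=S_R(q)$ and $F_t=u^{-1}(t)$. Define $h_t(v)\in(0,R)$ by $u(\gamma_v(h_t(v)))=t$. By uniqueness and compactness $h_t(v)$ is continuous in $(t,v)$. The map
\[
e_t:S\to F_t,\qquad e_t(v)=\gamma_v(h_t(v)),
\]
is a continuous surjection. Its fibre through $v$ is the fibre of $\pi_{h_t(v)}$ through $v$. We fix $t$, write $h=h_t$, and show first that $F_t\cong S^3$.

\emph{Step 1: staircases.} Let $k$ be so large that $2^{-k}R<\min h$. Put $s_j=j2^{-k}R$ and
\[
A_j=\pi_{s_j}^{-1}\big(\pi_{s_j}(\{h\leq s_{j+1}\})\big),\qquad 1\leq j<2^k .
\]
These sets are closed, and the last one is $S$. For $1\leq j\leq2^k$ call $v,w\in S$ \emph{$j$-equivalent} if $\pi_{s_j}(v)=\pi_{s_j}(w)$, or if $v,w\in A_i$ and $\pi_{s_i}(v)=\pi_{s_i}(w)$ for some $i<j$. The points related to $v$ form the fibre of $\pi_{s_i}$ through $v$, where $i$ is the least index such that $v\in A_i$ or $i=j$. This index is constant on that fibre, because $A_l$ is a union of fibres of $\pi_{s_i}$ for $l\leq i$. So we have defined a closed equivalence relation. Let $Q_j$ be the quotient of $S$, a compact metrisable space. Then $Q_1=S_{s_1}(q)\cong S^3$.

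Consider the natural map $Q_{j+1}\to Q_j$, and let $C\subset Q_j$ be the image of $A_1\cup\dots\cup A_j$. Over the closed set $C$ the map is bijective. The complement of $C$ is an open subset of $S_{s_j}(q)$, and over it the map is the radial projection $S_{s_{j+1}}(q)\to S_{s_j}(q)$. By Lemma \ref{lem:cellular} and Theorem \ref{thm:CE} we can replace this part of the map by a homeomorphism, with an error that tends to zero at $C$. The result is a continuous bijection $Q_{j+1}\to Q_j$, and hence a homeomorphism. By induction $Q^k:=Q_{2^k}$ is a $3$-sphere. The quotient map $S\to Q^k$ is cellular by Lemma \ref{lem:cellular}, so it is a near-homeomorphism.

\emph{Step 2: passing to the limit.} Two points $v,w$ have the same image in $Q^k$ if and only if there are a point $z\in S$ and a multiple $s\in(0,R)$ of $2^{-k}R$ with
\begin{equation}\label{eq:stair}
\pi_s(z)=\pi_s(v)=\pi_s(w)\quad\text{and}\quad h(z)\leq s+2^{-k}R .
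\end{equation}
If this holds for $k+1$, then rounding $s$ down shows that it holds for $k$. The rounded value is positive because $h(z)>2^{-k}R$. We obtain maps $Q^{k+1}\to Q^k$, and these are near-homeomorphisms by \eqref{eq:factor}.

If $e_t(v)=e_t(w)$, then \eqref{eq:stair} can be satisfied for every $k$ with $z=v$. Conversely, suppose that it can be satisfied for all large $k$. A limit of a subsequence gives $z$ and $s\geq h(z)$ with $\pi_s(z)=\pi_s(v)=\pi_s(w)$. Then both $\gamma_v$ and $\gamma_w$ pass through $e_t(z)\in F_t$, and so $e_t(v)=e_t(w)$. Thus the continuous surjection $S\to\varprojlim Q^k$ has the same fibres as $e_t$. By Theorem \ref{thm:brown} we have $F_t\cong\varprojlim Q^k\cong S^3$.

\emph{Step 3: varying the level.} We now know that each $e_t$ is a cellular map between $3$-spheres, and hence a near-homeomorphism. For $t,t'\in[a,b]$ the functions $h_t$ and $h_{t'}$ agree nowhere unless $t=t'$. Since $S$ is connected we can assume $h_t\leq h_{t'}$. Then $e_t=\beta\circ e_{t'}$ for a map $\beta:F_{t'}\to F_t$ that moves points by at most $\max|h_{t'}-h_t|$. By \eqref{eq:factor} it is a near-homeomorphism. So Theorem \ref{thm:DH} applies.
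\end{proof}

\subsection{Product neighbourhoods}\label{sub:product}

\begin{dfn}
A point $y\in X\setminus E$ is \emph{regular} for a continuous function $u:X\to\R$ if on some ball about $y$ we can write $u=\min(g_1,\dots,g_m)$, where the $g_j$ are continuous convex functions with $g_j(y)=u(y)$, and if this ball contains a point $q$ with $g_j(q)<u(y)$ for all $j$.
\end{dfn}

By convexity $q$ can be moved along $[q,y]$ arbitrarily close to $y$. In particular, it suffices to find $q$ in a larger ball on which the $g_j$ are convex.

\begin{lem}\label{lem:regular}
A function $u$ is a topological submersion at each of its regular points. If all points of $u^{-1}([a,b])$ are regular, then $u$ is a trivial bundle over a neighbourhood of $[a,b]$ whose fibre is a closed, possibly empty, $3$-manifold. In this case there is, for every $a'<a$, a homeomorphism $\{u\leq a\}\to\{u\leq b\}$ that fixes $\{u\leq a'\}$ pointwise.
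\end{lem}

\begin{proof}
Let $y$ be regular and $t=u(y)$. Choose $q$ with $\delta=d(q,y)$ so small that $\Bc_{3\delta}(q)$ is admissible and lies in the domain of the $g_j$. On this ball put
\[
\tilde g_j=\max(g_j,\,t+d_q-2\delta)\quad\text{and}\quad\tilde u=\min_j\tilde g_j .
\]
Then $\tilde u=u$ near $y$. Each $\tilde g_j$ is convex, less than $t$ at $q$, and at least $t+\delta$ on $S_{3\delta}(q)$. So for $t'$ close to $t$ it takes the value $t'$ exactly once on each radius, being smaller before and larger afterwards. The same then holds for $\tilde u$, and Proposition \ref{prp:star} gives the first claim. The others follow, since being a topological submersion is an open condition and $X$ is compact.
\end{proof}

We now fix a finite set $\{p_1,\dots,p_l\}\supset E$ such that the balls $B_1(p_i)$ cover $X$, and put
\[
f_i=d_{p_i}^2,\qquad f=\min_if_i,\qquad I(x)=\{i\mid f_i(x)=f(x)\}.
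\]
Then $0\leq f<1$. We call $x$ \emph{critical} if there is no $q\in X$ with $f_i(q)<f(x)$ for all $i\in I(x)$. The points $p_i$ are critical, and every point that is not critical is regular for $f$.

There are only finitely many critical points. Indeed, suppose that $x\neq x'$ are critical with $I(x)=I(x')$ and $f(x')\leq f(x)$. By strict convexity all $f_i$, $i\in I(x)$, are less than $f(x)$ at the midpoint of $[x,x']$, a contradiction.

Choose $\varepsilon\in(0,1)$ smaller than all positive critical values and so small that the balls $\Bc_{\sqrt\varepsilon}(p_i)$ are pairwise disjoint. For $t>\varepsilon$ put
\[
D_t=\{\varepsilon\leq f\leq t\}.
\]
By Lemma \ref{lem:regular} this is a compact $4$-manifold with boundary $\{f=\varepsilon\}\cup\{f=t\}$ whenever $t$ is not a critical value. Its homeomorphism type can only change at critical values.

\subsection{Attaching cones at critical points}\label{sub:critical}

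This section is devoted to the following statement.

\begin{prp}\label{prp:critical}
Let $c>0$ be a critical value and let $b>c$ be such that $(c,b]$ contains no critical value. If $D_a$ is smoothable for all $a<c$ sufficiently close to $c$, then $D_b$ is smoothable.
\end{prp}

We begin by choosing some constants. Let $C$ be the set of critical points with value $c$. Choose $R>0$ such that the balls $\Bc_R(x)$, $x\in C$, are admissible, pairwise disjoint and contained in $\{\varepsilon<f<b\}$, and such that $I(y)\subset I(x)$ for all $y\in\Bc_R(x)$.

For $x\in C$ we call a nonempty set $J\subset I(x)$ \emph{descending} if there is a point at which all $f_i$, $i\in J$, are less than $c$. For each $x$ and each descending $J$ choose a geodesic from $x$ to such a point. By convexity there is a constant $\theta>0$ such that $f_i\leq c-4\theta d_x$ along each of these finitely many geodesics, for all $i$ in the corresponding set $J$.

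Let $0<r\leq R/4$ be smaller than the lengths of these geodesics and put
\[
a=c-\theta r .
\]
The point $q_{x,J}$ at distance $r/2$ from $x$ on the chosen geodesic satisfies
\begin{equation}\label{eq:descent}
d_x(q_{x,J})<r\quad\text{and}\quad f_i(q_{x,J})<a\quad\text{for all }i\in J.
\end{equation}
We take $r$ so small that $a>\varepsilon$, that $c$ is the only critical value in $[a,b]$, that $D_a$ is smoothable, and that the conclusion of the next lemma holds.

\begin{lem}\label{lem:alternative}
Let $r$ be sufficiently small. Then for every $x\in C$, every $i\in I(x)$ and every radius $\gamma$ of $\Bc_R(x)$ the function $\phi=f_i\circ\gamma$ has at least one of the following properties.
\begin{enumerate}
\item[(a)] $\phi$ is strictly decreasing on $[0,2r]$.
\item[(b)] $\phi(s)\geq c-\theta s/2$ for all $s\in[0,2r]$.
\end{enumerate}
\end{lem}

\begin{proof}
As $s$ decreases to $0$, the quotient $(\phi(s)-c)/s$ decreases to $\phi'(0)$. For $\gamma=\gamma_v$ the first variation formula gives $\phi'(0)=-2\sqrt c\cos\angle_x(v,p_i)$, which is continuous in $v\in S_R(x)$ \cite[II.3.3, II.3.6]{BH}. By Dini's theorem the convergence is uniform in $v$. So for small $r$ we have $\phi(4r)\leq c+4r\phi'(0)+\theta r/2$ for all $x$, $i$ and $\gamma$.

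If $\phi'(0)\geq-\theta/2$, then (b) holds by convexity. Otherwise the inequality $\phi(2r)\geq c+2r\phi'(0)$ gives
\[
\phi(4r)-\phi(2r)\leq2r\phi'(0)+\theta r/2<0,
\]
and (a) holds by convexity.
\end{proof}

For $x\in C$ we put
\[
V_x=\Bc_r(x)\cap\{f\geq a\}\quad\text{and}\quad P_x=V_x\cap D_a=\Bc_r(x)\cap\{f=a\}.
\]
The next three lemmas verify the hypotheses of Lemma \ref{lem:gluing}.

\begin{lem}\label{lem:cone}
The set $V_x$ is a closed $4$-ball with boundary $P_x\cup(S_r(x)\cap\{f\geq a\})$.
\end{lem}

\begin{proof}
On $\Bc_{2r}(x)$ consider the function
\[
w=\max\Big(\frac{d_x}{r},\frac{c-f}{\theta r}\Big)=\max\Big(\frac{d_x}{r},\max_{i\in I(x)}\frac{c-f_i}{\theta r}\Big).
\]
We have $V_x=\{w\leq1\}$. Along a given radius the indices $i$ with property (b) can be omitted from the maximum, and all remaining terms are strictly increasing. So $w$ increases strictly along every radius, from $0$ to at least $2$. By Proposition \ref{prp:star} the map $w:V_x\setminus\{x\}\to(0,1]$ is a locally trivial, and hence trivial, bundle with fibre $S^3$. Therefore $V_x$, the one-point compactification of $V_x\setminus\{x\}$, is the cone over $\{w=1\}\cong S^3$.
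\end{proof}

\begin{lem}\label{lem:region}
The set $P_x$ is a compact $3$-manifold with boundary $S_r(x)\cap\{f=a\}$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:boundary} to the closed $3$-manifold $F=\{f=a\}$ and to $\rho=d_x$. Let $y\in F\cap S_r(x)$. The set $J=I(y)$ is descending because $a<c$. Put $q=q_{x,J}$ and $g=\min_{i\in J}f_i$, so that $g=f$ near $y$.

For $z\in F$ near $y$ and small $s\geq0$ let $z_s$ be the point of $[z,x]$ at distance $s$ from $z$. We claim that $f_i(z_s)\geq a$ for all $i\in I(x)$. To see this, apply Lemma \ref{lem:alternative} to a radius through $z$. In case (a) we have $f_i(z_s)\geq f_i(z)\geq a$, and in case (b) we have $f_i(z_s)\geq c-\theta r=a$.

By \eqref{eq:descent} and convexity there is thus exactly one point $H_s(z)$ on $[q,z_s]$ at which $g=a$. It depends continuously on $(s,z)$, and $H_0(z)=z$. Hence for $(s,z)$ near $(0,y)$ it is close to $y$ and lies in $F$. Finally, convexity of $d_x$ gives
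\[
d_x(H_s(z))\leq\max(d_x(q),d_x(z_s))=d_x(z)-s .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:union}
The set $N=D_a\cup\bigcup_{x\in C}V_x$ is a $4$-manifold homeomorphic to $D_b$. Its boundary is obtained from $\partial D_a\cup\bigcup_x\partial V_x$ by removing the interiors of the $P_x$.
\end{lem}

\begin{proof}
For $x\in C$ put $g_x=a+(b-a)(d_x-r)/r$, and let $u$ be the minimum of $f$ and all the $g_x$. We have $\{g_x\leq a\}=\Bc_r(x)$ and $\{g_x\leq b\}=\Bc_{2r}(x)\subset\{\varepsilon<f<b\}$. Hence
\[
\{u\leq a\}\cap\{f\geq\varepsilon\}=N\quad\text{and}\quad\{u\leq b\}\cap\{f\geq\varepsilon\}=D_b .
\]
We claim that every point $y$ with $t=u(y)\in[a,b]$ is regular for $u$.

First suppose that $g_x(y)>t$ for all $x\in C$. Then $u=f$ near $y$. Since $u<a$ on $C$, the point $y$ is not critical, and so it is regular.

Now suppose that $g_x(y)=t$ for some $x\in C$. Then $r\leq d_x(y)\leq2r$, and $x$ is unique. Let $J=\{i\mid f_i(y)=t\}\subset I(x)$. Near $y$ the function $u$ is the minimum of $g_x$ and the $f_i$, $i\in J$. We need a point $q$ at which all these functions are less than $t$. If $J$ is empty we take $q=x$. If $J$ is descending we take $q=q_{x,J}$ and use \eqref{eq:descent}. In the remaining case we have $t>c$, for otherwise all $f_i$, $i\in J$, would be less than $c$ at the midpoint of $[x,y]$. So we can again take $q=x$. This proves the claim.

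Since $u\leq\varepsilon<a$ on $\{f\leq\varepsilon\}$, Lemma \ref{lem:regular} shows that $N$ is homeomorphic to $D_b$ and has boundary $\{f=\varepsilon\}\cup\{u=a\}$. By Lemmas \ref{lem:cone} and \ref{lem:region} this is the set described in the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:critical}]
By the last three lemmas we can apply Lemma \ref{lem:gluing} to $D=D_a$ and to the disjoint unions $V=\bigcup_xV_x$ and $P=\bigcup_xP_x$. Hence $N\cong D_b$ is smoothable.
\end{proof}

\subsection{Conclusion of the proof}\label{sub:conclusion}

For $t$ slightly larger than $\varepsilon$ the manifold $D_t$ is the product of a closed $3$-manifold and an interval, so it is smoothable. By Lemma \ref{lem:regular}, Proposition \ref{prp:critical} and induction over the critical values, $D_1=\{f\geq\varepsilon\}$ is smoothable.

On each punctured ball $\Bc_{\sqrt\varepsilon}(p_i)\setminus\{p_i\}$ the function $f$ is a trivial bundle over $(0,\varepsilon]$, again by Lemma \ref{lem:regular}. So $\Bc_{\sqrt\varepsilon}(p_i)$ is the cone over the closed $3$-manifold $L_i=S_{\sqrt\varepsilon}(p_i)$. We have shown that $X$ is obtained from the compact smooth manifold $D_1$, whose boundary is the disjoint union of the $L_i$, by attaching a cone to each $L_i$.

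\begin{proof}[Proof of the Theorem]
(i) We can assume that $X$ is connected. Noncompact connected $4$-manifolds are smoothable by a theorem of Quinn \cite{Qui}, so let $X$ be compact. Then the above applies with $E=\emptyset$. By Theorem \ref{thm:spheres} each $L_i$ is homeomorphic, and hence diffeomorphic, to $S^3$. A diffeomorphism $L_i\to S^3$ extends radially to a homeomorphism from the cone over $L_i$ to the unit ball in $\R^4$. Thus $X$ is homeomorphic to the smooth manifold obtained by gluing unit balls to $D_1$ along these diffeomorphisms.

(ii) By \cite{LN} there is a finite set $E$ such that $X\setminus E$ is a $4$-manifold, so the above applies again. We triangulate the smooth manifold $D_1$ and extend the triangulation over the cones.
\end{proof}

\subsection{An aspherical example and higher dimensions}\label{sub:higher}

Davis and Januszkiewicz constructed a compact locally $\CAT(0)$ polyhedral homology $4$-manifold $G$ and a closed topological $4$-manifold $N$ homotopy equivalent to it that is spin and has signature $8$ \cite[Section~5a]{DJ}. In particular, $N$ is aspherical and $\pi_1(N)$ is a $\CAT(0)$ group. By Rokhlin's theorem no closed manifold homotopy equivalent to $N$ is smoothable. By our theorem none of these manifolds admits a metric of curvature bounded above, let alone a locally $\CAT(0)$ metric.

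The same example shows that part (i) fails in every dimension $n\geq5$. The product of $G$ with a flat torus of dimension $n-4$ is locally $\CAT(0)$, and it is a topological manifold by the double suspension theorem. However, it admits no piecewise linear structure, and hence no smooth one (cf. \cite[Section~5a]{DJ} and \cite{DJL}).

\end{document}
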